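\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Moduli spaces of K3 surfaces]{On the uniruledness of the moduli spaces of\\ K3 surfaces of genus at most 25}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\FF_g$ of polarized K3 surfaces of genus $g$ is uniruled,
and hence has Kodaira dimension $-\infty$, for $g=21,23,24$ and $25$.
Combined with the results of Mukai and Farkas--Verra in genus $20$ and $22$,
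our argument gives the same conclusion for every $g\le 25$.
The proof bounds the weight of an orthogonal modular form from below
by restricting it to Noether--Lefschetz loci of codimension one and two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In a series of papers \cite{M1}, \cite{M2}, \cite{M3}, \cite{M4}, \cite{M5},
Mukai showed that the $19$-dimensional moduli space $\FF_g$ of polarized complex K3 surfaces of genus $g$
is unirational for $g\le 13$ and for $g=16,18,20$.
Special cubic fourfolds later gave the cases $g=14$ (Nuer \cite{N}, Farkas--Verra \cite{FV1})
and $g=22$ (Farkas--Verra \cite{FV2}).
At the other end, Gritsenko, Hulek and Sankaran \cite{GHS1} proved that $\FF_g$ is of general type for $g>62$
and for several smaller values,
and that its Kodaira dimension is non-negative for $g\ge 41$ with at most four exceptions.
It is an open problem to determine the Kodaira dimension in the range between these results.

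Each of these unirationality results rests on a construction which is special to the genus.
There is also a numerical approach, which needs no such construction.
A pluricanonical form on $\FF_g$ gives a modular form of weight $19\nu$
which vanishes to order at least $\nu$ along the divisor of nodal surfaces.
As Bruinier \cite{Br} observed, the weight of a modular form is the degree of its divisor,
and the degrees of Noether--Lefschetz divisors are coefficients of an Eisenstein series.
Peterson \cite{P} applied this to the canonical class of $\FF_g$,
and Barros--Beri--Flapan--Williams \cite{BBFW} applied it to moduli spaces of hyperk\"ahler manifolds.
A related criterion, which uses reflective forms, is due to Gritsenko--Hulek \cite{GH}.
However, the degree of the nodal divisor is about $75/\sqrt{g-1}$,
and this exceeds $19$ only for $g\le 16$.

Our aim is to carry the numerical approach beyond this limit.
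We obtain two results:
\begin{itemize}
\item (Lower bound for weights)
Suppose that $g\le 25$ and $g\ne 20,22$.
Then a nonzero modular form which vanishes to order $\nu\ge1$ along the nodal divisor of $\FF_g$
has weight greater than $19.02\,\nu$.
This is Theorem \ref{main1}.
\item (Kodaira dimension)
The space $\FF_g$ is uniruled, and so has Kodaira dimension $-\infty$, for every $g\le 25$.
This is Theorem \ref{main2}.
\end{itemize}
To our knowledge, the Kodaira dimension was not known for $g=21,23,24,25$.
We claim no novelty for the other values of $g$, and we do not prove unirationality.

The point of the proof is that vanishing along the nodal divisor forces vanishing along other divisors.
If a form of weight $k$ vanishes to order $a$ along a Noether--Lefschetz divisor $Z$,
then its quasi-pullback to $Z$, in the sense of \cite{BKPS}, has weight $k+a$.
When $Z$ has small discriminant, the nodal locus has large degree on $Z$, and so $a$ must be positive.
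The new zeros meet one another and force further zeros, until their total degree exceeds the weight.
Intersection numbers of this kind were used by Barros--Flapan--Zuffetti \cite{BFZ}
to find extremal divisors on $\FF_g$.
For $g\ge 23$, one restriction is not enough for our argument, and we repeat it on $Z$ itself.
The steps are arranged in the following way:
\[
\begin{array}{lcl}
\text{no restriction} & \Longrightarrow & g\le 16,\\[2pt]
\text{restriction to } Z_{49} \text{ and } Z_{41} & \Longrightarrow & g=17,18,19,21,\\[2pt]
\text{restriction to divisors of } Z_{64} & \Longrightarrow & g=23,\\[2pt]
\text{restriction to divisors of } Z_{64} \text{ and } Z_{73} & \Longrightarrow & g=24,25.
\end{array}
\]
Here,
\begin{itemize}
\item $Z_\delta$ stands for a Noether--Lefschetz divisor of discriminant $\delta$;
\item the first two lines are proved in \S\ref{low};
\item the last two lines are proved in \S\ref{final}, by means of Propositions \ref{Z64} and \ref{Z73}.
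\end{itemize}
Every numerical coefficient is a short sum of explicit powers and can be checked with a calculator.

\subsection*{Notations}
All varieties are over $\C$.
For an even lattice $M$, we put $Q(x)=(x,x)/2$, $A_M=M^\vee/M$ and $\delta(M)=|A_M|$.
An element of $A_M$ is regarded as a coset of $M$.
A vector of $M^\vee$ is called primitive if it is primitive in $M^\vee$.
A root of $M$ is a vector $r\in M$ with $Q(r)=1$.
We write $U$ for the hyperbolic plane and $E_8$ for the positive definite even unimodular lattice of rank $8$.
Our bilinear forms are the negatives of the intersection forms on K3 surfaces.
For a real number $x$, we put $x_+=\max\{x,0\}$.

\section{Orthogonal modular forms}
This section collects the facts on lattices, modular forms and Heegner divisors which we need.

\subsection{Lattices}
Let $M$ be an even lattice of signature $(m-2,2)$ with $m\in\{19,20,21\}$.
We call $M$ admissible if, for every prime $p$,
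the lattice $M\otimes\Z_p$ has an orthogonal summand isomorphic to $(U\otimes\Z_p)^{m-11}$.
For a primitive vector $y$ with $Q(y)>0$, we put $M_y=M\cap y^\perp$,
and we denote by
\[
x_y=x-\frac{(x,y)}{2Q(y)}\,y
\]
the orthogonal projection of $x\in M\otimes\Q$ to $y^\perp$.

\begin{lem}\label{lattice}
Let $M$ be admissible of rank $m\ge 20$, and let $y$ be as above.
\begin{enumerate}
\item The lattice $M_y$ is admissible, and $\delta(M_y)=2Q(y)\delta(M)$.
\item Let $\beta\in A_M$ and $b\in(\beta,y)+\Z$.
Then $x\mapsto x_y$ is a bijection from $\{x\in\beta \mid (x,y)=b\}$ onto a class $\beta_b\in A_{M_y}$.
For such $x$, we have $Q(x_y)=Q(x)-b^2/(4Q(y))$, and $x$ is primitive whenever $x_y$ is primitive.
\end{enumerate}
\end{lem}
\begin{proof}
Since $y$ is primitive, there is $v\in M$ with $(v,y)=1$, and $M=M_y\oplus\Z v$ as groups.
The component of $v$ orthogonal to $M_y$ is $y/(y,y)$, so that $\delta(M)=\delta(M_y)/(y,y)$.
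Every vector of $(U\otimes\Q_p)^{m-11}$ can be moved into the first plane
by an isometry of $(U\otimes\Z_p)^{m-11}$.
Applying this to the component of $y$, we see that $M_y\otimes\Z_p$ contains $(U\otimes\Z_p)^{m-12}$,
which is unimodular and hence splits off.
This proves (1).

The set in (2) is a coset of $M_y$, and the projection maps $M^\vee$ into $M_y^\vee$.
The assertions in (2) follow.
\end{proof}

\subsection{Modular forms and quasi-pullbacks}
Let $\DD_M^\bullet$ be a connected component of $\{z\in M\otimes\C \mid (z,z)=0,\ (z,\bar z)<0\}$,
and put $\DD_M=\DD_M^\bullet/\C^\times$.
We denote by $\Oo^+(M)$ the group of isometries of $M$ preserving $\DD_M$.
A modular form of weight $k$ for $M$ is a holomorphic function $F$ on $\DD_M^\bullet$
which is homogeneous of degree $-k$ and invariant under a subgroup of finite index in $\Oo^+(M)$.
All modular forms below are assumed to be nonzero.

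A vector $x\in M^\vee$ with $Q(x)>0$ defines a smooth irreducible divisor $x^\perp$ in $\DD_M$.
We write $\ord_x(F)$ for the order of $F$ along it.
For a primitive vector $y$ with $Q(y)>0$, the quasi-pullback of $F$ is
\[
F_y=\frac{F(z)}{(z,y)^{\ord_y(F)}}\bigg|_{\DD_{M_y}^\bullet}.
\]
See \cite{BKPS} and \cite[\S 6]{GHS1}.

\begin{lem}\label{pullback}
The function $F_y$ is a modular form of weight $k+\ord_y(F)$ for $M_y$, and
\[
\dv(F_y)\ \ge\ \frac12\sum_x \ord_x(F)\cdot (x_y)^\perp,
\]
where $x$ runs over the primitive vectors of $M^\vee$ with $Q(x_y)>0$.
\end{lem}
\begin{proof}
The function $F_y$ is holomorphic, nonzero and homogeneous of degree $-k-\ord_y(F)$.
It is invariant under the isometries which fix both $F$ and $y$,
and these restrict to a subgroup of finite index in $\Oo^+(M_y)$.
Locally on $\DD_M^\bullet$, the function $F$ is divisible by the product of the $(z,x)^{\ord_x(F)}$,
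where $x$ runs over the primitive vectors with $Q(x)>0$, taken up to sign.
Since $(z,x)=(z,x_y)$ for $z\in y^\perp$, we obtain the inequality.
\end{proof}

\subsection{Degrees of Heegner divisors}
Let $Z$ be a divisor on $\DD_M$ which is invariant under a neat subgroup $\Gamma$ of finite index in $\Oo^+(M)$.
The Baily--Borel compactification of $\Gamma\backslash\DD_M$ is a normal projective variety of dimension $m-2$,
and its boundary has dimension at most $1$.
It carries an ample line bundle $\lambda$, and the $\Gamma$-invariant forms of weight $k$ are sections of $\lambda^k$.
We put
\[
\deg(Z)=\frac{\lambda^{m-3}\cdot\overline{\Gamma\backslash Z}}{\lambda^{m-2}}.
\]
This number is independent of $\Gamma$.
It is non-negative if $Z$ is effective, and $\deg(\dv(F))=k$ if $F$ has weight $k$ (cf.\ \cite{Br}).

For $\alpha\in A_M$ and a positive number $t\in Q(\alpha)+\Z$, we put
\[
H(\alpha,t)=\sum_{x\in\alpha,\ Q(x)=t}x^\perp .
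\]
If $\alpha=-\alpha$, both $x$ and $-x$ are counted.
We denote by $P(\alpha,t)$ the part of this sum in which $x$ is primitive.
We use the Siegel--Weil formula in the following form.
The degrees are identified with coefficients of an Eisenstein series in \cite{Ku} and \cite{BKn},
and these coefficients are computed in \cite{BKs}.

\begin{thm}[\cite{Ku}, \cite{BKn}, \cite{BKs}]\label{SW}
We have
\[
\deg H(\alpha,t)=\frac{(2\pi)^{m/2}\,t^{m/2-1}}{\Gamma(m/2)\sqrt{\delta(M)}}\prod_p\mu_p(\alpha,t),
\]
where
$\mu_p(\alpha,t)=\lim_{e\to\infty}p^{-e(m-1)}\,\#\{x\in\alpha/p^eM \mid Q(x)\equiv t \bmod p^e\}$.
\end{thm}

Only a lower bound will be needed. We put
\[
c_{21}=211.8,\qquad c_{20}=263.7,\qquad c_{19}=319.3 .
\]

\begin{prop}\label{degree}
If $M$ is admissible of rank $m$, then
\[
\deg P(\alpha,t)\ \ge\ \frac{c_m\,t^{m/2-1}}{\sqrt{\delta(M)}} .
\]
\end{prop}
\begin{proof}
By M\"obius inversion, the formula in Theorem \ref{SW} holds for $P(\alpha,t)$
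if, in $\mu_p(\alpha,t)$, we count only the vectors $x\notin pM^\vee$.
Put $\kappa=m-11$, and write $M\otimes\Z_p=(U\otimes\Z_p)^\kappa\oplus M'$ and $x=x_0+x'$ accordingly.
For each $x'$, we have $t-Q(x')\in\Z_p$.
For any $c\in\mathbb{F}_p$, the equation $Q(x_0)=c$ has at least $p^{2\kappa-1}-p^{\kappa-1}$
nonzero solutions in $\mathbb{F}_p^{2\kappa}$.
These solutions are smooth, and their lifts satisfy $x\notin pM^\vee$.
By Hensel's lemma, the modified density is at least $1-p^{-\kappa}$.
Finally, the number
\[
\frac{(2\pi)^{m/2}}{\Gamma(m/2)\,\zeta(m-11)}
\]
is equal to $211.89\ldots$, $263.73\ldots$ and $319.39\ldots$ for $m=21$, $20$ and $19$, respectively.
\end{proof}

\section{Kodaira dimension of $\FF_g$}
We now state the two main theorems, and deduce the second from the first.

\subsection{Statements}
Put $d=g-1\ge 1$ and
\[
L_d=U^2\oplus E_8^2\oplus\Z w,\qquad (w,w)=2d.
\]
This is an admissible lattice of rank $21$.
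Let $\Gamma_d$ be the subgroup of $\Oo^+(L_d)$ which acts trivially on $A_{L_d}$.
By the Torelli theorem, $\FF_g$ is birational to $\Gamma_d\backslash\DD_{L_d}$ (see \cite{GHS1}).

\begin{thm}\label{main1}
Suppose that $d\le 24$ and $d\ne 19,21$.
Let $F$ be a modular form of weight $k$ for $L_d$, and let $\nu\ge1$.
If $\ord_r(F)\ge\nu$ for every root $r$ of $L_d$, then $k>19.02\,\nu$.
\end{thm}

\begin{thm}\label{main2}
For $2\le g\le 25$, the moduli space $\FF_g$ is uniruled.
In particular, its Kodaira dimension is $-\infty$.
\end{thm}

Theorem \ref{main1} will be proved in \S\ref{low} and \S\ref{final}.

\subsection{Proof of Theorem \ref{main2}}
The spaces $\FF_{20}$ and $\FF_{22}$ are unirational by \cite{M2} and \cite{FV2}.
So we may assume that Theorem \ref{main1} applies to $d=g-1$.

Put $X=\Gamma_d\backslash\DD_{L_d}$.
Let $\widetilde X$ be a projective resolution of the Baily--Borel compactification of $X$
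which is an isomorphism over the smooth locus of $X$.
The pullback of $\lambda$ to $\widetilde X$ is a big $\Q$-line bundle.
By \cite[Corollary 0.3]{BDPP}, a smooth projective variety is uniruled
if its canonical class is not pseudo-effective.

Suppose that $K_{\widetilde X}$ is pseudo-effective.
Then $K_{\widetilde X}+\lambda/100$ is big,
so that $\nu(K_{\widetilde X}+\lambda/100)$ has a nonzero section for a sufficiently divisible $\nu$.
We restrict this section to the smooth locus of $X$ and pull it back to $\DD_{L_d}$.
Since $X$ is normal, the pullback is holomorphic outside a subset of codimension at least $2$, and hence everywhere.
The canonical bundle of $\DD_{L_d}$ is the automorphic bundle of weight $19$ and character $\det$.
We therefore obtain a modular form $F$ of weight $19.01\,\nu$.

For each root $r$, the reflection in $r$ belongs to $\Gamma_d$,
so that $\DD_{L_d}\to X$ is ramified along $r^\perp$.
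Hence $\ord_r(F)\ge\nu$.
This contradicts Theorem \ref{main1}.
\qed

\section{Restriction from $\Oo(M)$ to $\Oo(M_y)$}
Here we derive linear inequalities between the weight of a modular form and its orders of vanishing.
They already give Theorem \ref{main1} for $d\le 20$.
Throughout this section, $M$ is an admissible lattice of rank $m\in\{20,21\}$,
and $F$ is a modular form of weight $k$ for $M$.

\subsection{Basic inequalities}
For $\alpha\in A_M$, let $t(\alpha)$ be the unique element of $Q(\alpha)+\Z$ with $0<t(\alpha)\le 1$.
Let $\PP(\alpha)$ be the set of primitive vectors $x\in\alpha$ with $Q(x)=t(\alpha)$.
It is non-empty by Proposition \ref{degree}, and $\PP(0)$ consists of roots.
We put
\[
o_F(\alpha)=\min\{\ord_x(F)\mid x\in\PP(\alpha)\},
\]
so that $o_F(\alpha)=o_F(-\alpha)\ge0$.
For $\alpha,\beta\in A_M$, we define
\begin{align*}
K(*,\beta)&=\frac{c_m}{2\sqrt{\delta(M)}}\;t(\beta)^{m/2-1},\\
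K(\alpha,\beta)&=\frac{c_{m-1}}{2\sqrt{2t(\alpha)\delta(M)}}
\sum_{b\in(\alpha,\beta)+\Z}\Bigl(t(\beta)-\frac{b^2}{4t(\alpha)}\Bigr)_+^{(m-3)/2}.
\end{align*}

\begin{prop}\label{ineq}
\begin{enumerate}
\item We have $k\ge\sum_{\beta\in A_M}K(*,\beta)\,o_F(\beta)$.
\item For each $\alpha\in A_M$, we have $k+o_F(\alpha)\ge\sum_{\beta\in A_M}K(\alpha,\beta)\,o_F(\beta)$.
\end{enumerate}
\end{prop}
\begin{proof}
A divisor $x^\perp$ has exactly two primitive normal vectors. Hence
\[
\dv(F)\ge\frac12\sum_\beta o_F(\beta)\,P(\beta,t(\beta)).
\]
Taking degrees and using Proposition \ref{degree}, we obtain (1).

For (2), choose $y\in\PP(\alpha)$ with $\ord_y(F)=o_F(\alpha)$.
Consider the pairs $(\beta,b)$ with $b\in(\alpha,\beta)+\Z$ and
\[
t_{\beta,b}:=t(\beta)-\frac{b^2}{4t(\alpha)}>0.
\]
By Lemma \ref{lattice} (2), each primitive vector $x'\in\beta_b$ with $Q(x')=t_{\beta,b}$
is the projection of a unique $x\in\PP(\beta)$ with $(x,y)=b$.
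Distinct triples $(\beta,b,x')$ give distinct vectors $x$.
Therefore Lemma \ref{pullback} gives
\[
\dv(F_y)\ge\frac12\sum_{(\beta,b)}o_F(\beta)\,P(\beta_b,t_{\beta,b}).
\]
The left hand side has degree $k+o_F(\alpha)$.
Now (2) follows from Lemma \ref{lattice} (1) and Proposition \ref{degree} applied to $M_y$.
\end{proof}

\begin{rem}
The inequality (2) can be almost sharp.
For $L_1$, there is a form of weight $75$ with $o_F(0)=1$ and $o_F(\alpha)=57$,
where $\alpha$ is the nonzero class (see \cite{BKPS}).
For this form, (2) reads $75+57\ge 131.85$.
\end{rem}

To apply Proposition \ref{ineq} to $F_y$ in place of $F$, we need lower bounds for the orders of $F_y$.

\begin{lem}\label{descent}
Let $\alpha\in A_M$ with $t(\alpha)>1/4$, and let $y\in\PP(\alpha)$.
\begin{enumerate}
\item If $t_{\beta,b}>0$, then $t(\beta_b)=t_{\beta,b}$ and $o_{F_y}(\beta_b)\ge o_F(\beta)$.
In particular, $o_{F_y}(0)\ge o_F(0)$.
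\item Let $\rho\in A_{M_y}$ be the class $\beta_b$ for $\beta=0$ and $b=1$.
Then $o_{F_y}(\rho)\ge o_F(0)+o_F(\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $0<t_{\beta,b}\le1$, the assertion (1) follows from Lemmas \ref{lattice} and \ref{pullback}.
For (2), let $x'\in\PP(\rho)$.
Then $x'=r_y$ for some $r\in\PP(0)$ with $(r,y)=1$.
The vector $y-r$ lies in $\alpha$, satisfies $Q(y-r)=Q(y)$ and projects to $-x'$.
Hence $y-r\in\PP(\alpha)$.
As $r$ and $y-r$ are not proportional, both of them contribute to $\ord_{x'}(F_y)$ in Lemma \ref{pullback}.
\end{proof}

\subsection{Linear combinations}\label{tables}
For a non-empty subset $S\subset A_M$ with $S=-S$, we put
\[
o_F(S)=\min_{\beta\in S}o_F(\beta)
\quad\text{and}\quad
K(\cdot,S)=\sum_{\beta\in S}K(\cdot,\beta).
\]

\begin{lem}\label{combine}
Let $\mathcal S$ be a family of pairwise disjoint subsets as above, and let $S_1,\dots,S_n$ be distinct members of it.
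For $S\in\mathcal S$, suppose given numbers
\[
K_*(S)\le K(*,S)
\quad\text{and}\quad
K_i(S)\le\min_{\alpha\in S_i}K(\alpha,S)\quad(1\le i\le n).
\]
Let $w_*,w_1,\dots,w_n\ge0$ have sum $W>0$, and put $\Sigma(S)=w_*K_*(S)+\sum_i w_iK_i(S)$.
If $\Sigma(S_i)\ge w_i$ for $1\le i\le n$, then
\[
k\ \ge\ \sum_{S\in\mathcal S\setminus\{S_1,\dots,S_n\}}\frac{\Sigma(S)}{W}\,o_F(S).
\]
\end{lem}
\begin{proof}
Applying Proposition \ref{ineq} (2) to a class in $S_i$ at which $o_F$ is minimal, we get
$k+o_F(S_i)\ge\sum_S K_i(S)\,o_F(S)$.
Also $k\ge\sum_SK_*(S)\,o_F(S)$.
Adding these inequalities with the given weights, we obtain
\[
Wk+\sum_iw_i\,o_F(S_i)\ge\sum_S\Sigma(S)\,o_F(S).
\]
Since $o_F(S_i)\ge0$, the assertion follows.
\end{proof}

Each use of this lemma will be recorded in a table, with the following conventions:
\begin{itemize}
\item the columns are indexed by $\mathcal S$, and the rows by $*$ and $S_1,\dots,S_n$;
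the row $*$ is omitted when $w_*=0$;
\item a single class $\beta$ stands for the set $\{\pm\beta\}$;
\item each entry is a lower bound for $K$, obtained by keeping the terms in which $|b|$ is smallest and rounding down;
\item the last column lists the weights $w_i$ and their sum $W$, and the last row lists $\Sigma(S)$, rounded down.
\end{itemize}

\subsection{Low genus cases}\label{low}
We prove Theorem \ref{main1} for $d\le18$ and $d=20$.
We identify $A_{L_d}$ with $\Z/2d\Z$ by $\gamma\mapsto\gamma w/2d$, so that
\[
Q(\gamma)\equiv\frac{\gamma^2}{4d},\qquad(\gamma,\gamma')\equiv\frac{\gamma\gamma'}{2d}\pmod 1.
\]
By assumption, $o_F(0)\ge\nu$.

If $d\le15$, then Proposition \ref{ineq} (1) gives $k\ge 211.8\,\nu/(2\sqrt{30})>19.3\,\nu$.
This is the argument of \cite{P}.

Next, suppose that $d\in\{16,17,18\}$.
Put $S=\{\pm7\}$ if $d=16,17$, and $S=\{\pm7,\pm11\}$ if $d=18$.
For $\alpha\in S$, we have $t(\alpha)=49/4d$ and
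\begin{align*}
K(\alpha,0)&=\frac{263.7}{7}\Bigl(\frac12+\Bigl(\frac{49-d}{49}\Bigr)^9\Bigr)>19.4,\\
K(\alpha,S)&\ge\frac{263.7}{7}\Bigl(\Bigl(\frac{N}{49}\Bigr)^9+\Bigl(\frac{N'}{49}\Bigr)^9\Bigr)>1,
\end{align*}
where $(N,N')=(33,34)$, $(30,32)$ and $(31,33)$ for $d=16$, $17$ and $18$, respectively.
Hence $k>19.4\,\nu$ by Lemma \ref{combine}.

Finally, suppose that $d=20$.
Put $S_1=\{\pm7,\pm17\}$ and $S_2=\{\pm11,\pm19\}$.
On these sets, $t$ takes the values $49/80$ and $41/80$. We have the following table:
\[
\begin{array}{c|c|cc|c}
 & 0 & S_1 & S_2 & w\\ \hline
{*} & 16.74 & 0.635 & 0.116 & 5\\
S_1 & 19.17 & 0.790 & 0.129 & 35\\
S_2 & 20.69 & 0.706 & 0.164 & 6\\ \hline
\Sigma & 878.79 & 35.06 & 6.07 & 46
\end{array}
\]
For example, for $\alpha=7$, the pairs $(\beta,b)=\pm(7,9/40)$ and $\pm(17,-1/40)$ give
\[
K(7,S_1)\ge\frac{263.7}{7}\Bigl(\Bigl(\frac{29}{49}\Bigr)^9+\Bigl(\frac{30}{49}\Bigr)^9\Bigr)=0.7909\ldots.
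\]
By Lemma \ref{combine}, we obtain $k\ge(878.79/46)\,\nu>19.1\,\nu$, as required.

\section{Noether--Lefschetz divisors of discriminant $64$ and $73$}
It remains to treat $d=22,23,24$.
For this, we first bound the weights of modular forms for certain lattices $(L_d)_y$ of rank $20$.

\subsection{Discriminant forms}\label{disc}
Let $\gamma$ be an integer, and write $t(\gamma)=\delta/4d$ with $\delta=\gamma^2-4dh$ and $h\in\Z$.
Let $e,f$ be a basis of one of the summands $U$ of $L_d$, with $Q(e)=Q(f)=0$ and $(e,f)=1$.
By Eichler's criterion (\cite[Proposition 3.3]{GHS2}), the group $\Gamma_d$ acts transitively on $\PP(\gamma)$.
Hence, to describe $(L_d)_y$ and the class $\rho$ of Lemma \ref{descent} for $y\in\PP(\gamma)$, we may take
\[
y=\frac{\gamma}{2d}\,w+e-hf.
\]
Then $(L_d)_y=U\oplus E_8^2\oplus\Lambda$, where $\Lambda$ has the basis $\ell=w-\gamma f$, $E=-e-hf$ with Gram matrix
\[
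\begin{pmatrix}2d&\gamma\\ \gamma&2h\end{pmatrix}.
\]
In particular, the discriminant group $A$ of $(L_d)_y$ has order $\delta$.
Since $(f,y)=1$, the class $\rho$ is represented by $f_y$,
which satisfies $(f_y,\ell)=0$ and $(f_y,E)=-1$.

\subsection{Discriminant $64$}
Let $d\in\{22,23,24\}$ and $\gamma=8$, so that $h=0$ and $\delta=64$.
We use the basis $e_1=\ell-3E$ and $e_2$ of $\Lambda$ given below.
We denote by $(i,j)\in A$ the class of the vector $x\in\Lambda^\vee$ with $(x,e_1)=i$ and $(x,e_2)=j$.
\[
\begin{array}{c|c|c|c|c|c}
d & e_2 & \Lambda & A & 64\,Q(i,j) & \rho\\ \hline
22 & 2e_1+E & \langle-4\rangle\oplus\langle16\rangle & \Z/4\times\Z/16 & 2j^2-8i^2 & (3,5)\\
23 & 4e_1+E & \langle-2\rangle\oplus\langle32\rangle & \Z/2\times\Z/32 & j^2-16i^2 & (1,11)\\
24 & E & U(8) & \Z/8\times\Z/8 & 8ij & (3,7)
\end{array}
\]

\begin{prop}\label{Z64}
Let $y\in\PP(8)$, and let $G$ be a modular form of weight $u$ for $(L_d)_y$.
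Then $u\ge C_0\,o_G(0)+C_1\,o_G(\rho)$, where
\[
(C_0,C_1)=
\begin{cases}
(18.60,\ 0.819)&\text{if }d=22,\\
(18.86,\ 0.546)&\text{if }d=23,\\
(18.89,\ 0.478)&\text{if }d=24.
\end{cases}
\]
\end{prop}
\begin{proof}
We apply Lemma \ref{combine} with $m=20$.

First, let $d=22$. Put
\[
S_1=\{\pm(2,2)\},\quad S_2=\{\pm(2,6)\},\quad S_3=\{\pm(0,7),\pm(2,1)\}.
\]
The values of $64\,t$ on $\rho,S_1,S_2,S_3$ are $42,40,40,34$. The table is:
\[
\begin{array}{c|cc|ccc|c}
 & 0 & \rho & S_1 & S_2 & S_3 & w\\ \hline
S_1 & 18.313 & 0.917 & 0.479 & 0.479 & 0.298 & 100\\
S_2 & 18.313 & 0.563 & 0.479 & 0.479 & 0.144 & 47\\
S_3 & 19.534 & 0.868 & 0.644 & 0.312 & 0.210 & 46\\ \hline
\Sigma & 3590.5 & 158.08 & 100.03 & 84.76 & 46.22 & 193
\end{array}
\]
For example, the pairing of $(2,6)$ with $\rho$ is $3/8$ modulo $1$, and $b=3/8,-5/8$ give
\[
K((2,6),\{\pm\rho\})\ge\frac{319.3}{\sqrt{80}}\Bigl(\Bigl(\frac35\Bigr)^{17/2}+\Bigl(\frac12\Bigr)^{17/2}\Bigr)=0.5630\ldots.
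\]

Next, let $d=23$. Put
\[
S_1=\{\pm(0,13)\},\quad S_2=\{\pm(0,6)\},\quad S_3=\{\pm(0,10)\},\quad S_4=\{\pm(0,15)\},\quad S_5=\{\pm(1,7)\}.
\]
The values of $64\,t$ on $\rho,S_1,\dots,S_5$ are $41,41,36,36,33,33$. The table is:
\[
\begin{array}{c|cc|ccccc|c}
 & 0 & \rho & S_1 & S_2 & S_3 & S_4 & S_5 & w\\ \hline
S_1 & 18.156 & 0.397 & 0.558 & 0.111 & 0.259 & 0.119 & 0.107 & 102\\
S_2 & 19.069 & 0.834 & 0.358 & 0.254 & 0.254 & 0.103 & 0.063 & 49\\
S_3 & 19.069 & 0.358 & 0.834 & 0.254 & 0.254 & 0.063 & 0.103 & 64\\
S_4 & 19.791 & 0.761 & 0.843 & 0.227 & 0.139 & 0.139 & 0.073 & 26\\
S_5 & 19.791 & 0.843 & 0.761 & 0.139 & 0.227 & 0.073 & 0.139 & 26\\ \hline
\Sigma & 5035.8 & 145.97 & 169.53 & 49.54 & 64.63 & 26.72 & 26.10 & 267
\end{array}
\]

Finally, let $d=24$. Put
\begin{gather*}
S_1=\{\pm(1,5)\},\quad S_2=\{\pm(1,4),\pm(4,3)\},\quad S_3=\{\pm(3,4),\pm(4,1)\},\\
S_4=\{\pm(2,6)\},\quad S_5=\{\pm(2,2)\}.
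\end{gather*}
We have $64\,t=40$ on $\rho$ and $S_1$, and $64\,t=32$ on $S_2,\dots,S_5$. The table is:
\[
\begin{array}{c|cc|ccccc|c}
 & 0 & \rho & S_1 & S_2 & S_3 & S_4 & S_5 & w\\ \hline
{*} & 16.481 & 0.479 & 0.479 & 0.128 & 0.128 & 0.064 & 0.064 & 172\\
S_1 & 18.313 & 0.479 & 0.479 & 0.177 & 0.079 & 0.098 & 0.029 & 1000\\
S_2 & 20.066 & 0.296 & 0.660 & 0.140 & 0.206 & 0.063 & 0.063 & 329\\
S_3 & 20.066 & 0.660 & 0.296 & 0.206 & 0.140 & 0.063 & 0.063 & 237\\
S_4 & 20.066 & 0.734 & 0.734 & 0.127 & 0.127 & 0.110 & 0.110 & 175\\
S_5 & 20.066 & 0.220 & 0.220 & 0.127 & 0.127 & 0.110 & 0.110 & 106\\ \hline
\Sigma & 38143.6 & 966.96 & 1000.45 & 329.58 & 237.65 & 175.57 & 106.57 & 2019
\end{array}
\]

In each of the three tables, we have $\Sigma(S_i)\ge w_i$ for all $i$,
as well as $\Sigma(0)\ge C_0W$ and $\Sigma(\rho)\ge C_1W$.
Hence the proposition follows from Lemma \ref{combine}.
\end{proof}

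\subsection{Discriminant $73$}\label{sec73}
Let $(d,\gamma)=(23,21)$ or $(24,13)$. In both cases $\delta=73$, which is a prime.
We have $Q(\rho)\equiv-d/73 \pmod 1$, and $-23\equiv14^2$, $-24\equiv7^2\pmod{73}$.
Hence we can identify $A$ with $\Z/73\Z$ in such a way that
\[
Q(j)\equiv\frac{j^2}{73},\qquad (j,j')\equiv\frac{2jj'}{73}\pmod 1,
\]
with $\rho=14$ if $d=23$, and $\rho=7$ if $d=24$.
A class $j$ is determined up to sign by $t(j)$. We shall use the following classes:
\[
\begin{array}{c|ccccccc|cccc}
j & 22&25&29&16&6&20&18 & 11&7&14&28\\ \hline
73\,t(j) & 46&41&38&37&36&35&32 & 48&49&50&54
\end{array}
\]

\begin{prop}\label{Z73}
Let $y\in\PP(\gamma)$, and let $G$ be a modular form of weight $u$ for $(L_d)_y$. Then
\[
u\ \ge\ 17.74\,o_G(0)+0.585\,o_G(11)+0.91\,o_G(7)+0.83\,o_G(14)+0.4\,o_G(28).
\]
\end{prop}
\begin{proof}
We apply Lemma \ref{combine}, taking for $S_1,\dots,S_7$ the sets $\{\pm j\}$ with $j=22,25,29,16,6,20,18$.
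We divide the table into two parts. The columns $S_1,\dots,S_7$ are:
\[
\begin{array}{c|ccccccc|c}
 & 22&25&29&16&6&20&18 & w\\ \hline
22 & 0.471&0.240&0.043&0.046&0.031&0.063&0.025 & 1000\\
25 & 0.676&0.236&0.119&0.107&0.078&0.032&0.011 & 466\\
29 & 0.241&0.236&0.140&0.056&0.056&0.063&0.013 & 155\\
16 & 0.327&0.271&0.072&0.114&0.026&0.044&0.029 & 135\\
6  & 0.287&0.254&0.092&0.033&0.092&0.033&0.033 & 97\\
20 & 0.737&0.133&0.133&0.072&0.043&0.072&0.028 & 107\\
18 & 0.660&0.110&0.063&0.110&0.096&0.063&0.030 & 43\\ \hline
\Sigma & 1002.59&466.74&155.73&135.56&97.19&107.23&43.54 & 2003
\end{array}
\]
For example, the first entry comes from $b=19/73$ and $b=-54/73$:
\[
K(22,\{\pm22\})\ge\frac{319.3}{\sqrt{92}}
\Bigl(\Bigl(\frac{111}{184}\Bigr)^{17/2}+\Bigl(\frac{19}{46}\Bigr)^{17/2}\Bigr)=0.4716\ldots.
\]
We see that $\Sigma(S_i)\ge w_i$ for all $i$. The other columns are:
\[
\begin{array}{c|ccccc|c}
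 & 0&11&7&14&28 & w\\ \hline
22 & 17.098&0.545&0.904&0.729&0.4 & 1000\\
25 & 17.866&0.420&0.946&0.687&0.4 & 466\\
29 & 18.453&0.687&0.492&1.340&0.4 & 155\\
16 & 18.673&0.857&1.216&1.325&0.4 & 135\\
6  & 18.907&0.834&1.096&0.868&0.4 & 97\\
20 & 19.154&1.075&1.075&0.780&0.4 & 107\\
18 & 19.986&0.330&0.376&1.498&0.4 & 43\\ \hline
\Sigma & 35547.4&1173.01&1822.76&1667.78&801.2 & 2003
\end{array}
\]
For the column $28$, we have used only one value of $b$ with $|b|\le1/2$,
together with $32\le73\,t(\alpha)\le46$ and
\[
\frac{319.3}{\sqrt{92}}\Bigl(\frac{54}{73}-\frac{73}{512}\Bigr)^{17/2}>0.4 .
\]
Dividing the last row by $W=2003$, we obtain the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{final}
By \S\ref{low}, we may assume that $d\in\{22,23,24\}$.
All our inequalities are homogeneous in the weights and the orders of vanishing.
We divide these numbers by $\nu$, so that $o_F(0)\ge1$.
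We suppose that $k\le19.02$ and derive a contradiction.

Put $a=o_F(8)$, and choose $y\in\PP(8)$ along which $F$ has order $a$.
The form $F_y$ has weight $k+a$.
By Lemma \ref{descent}, it satisfies $o_{F_y}(0)\ge1$ and $o_{F_y}(\rho)\ge1+a$.
Hence Proposition \ref{Z64} gives $19.02+a\ge C_0+C_1(1+a)$, so that
\[
a\ \ge\ \frac{C_0+C_1-19.02}{1-C_1}\ \ge\
\begin{cases}
2.2&\text{if }d=22,\\
0.85&\text{if }d=23,\\
0.66&\text{if }d=24.
\end{cases}
\]

Suppose first that $d=22$. By Proposition \ref{ineq} (1), we have
\[
k\ \ge\ \frac{211.8}{\sqrt{44}}\Bigl(\frac12+\Bigl(\frac{8}{11}\Bigr)^{19/2}a\Bigr)
\ \ge\ 15.96+1.54\,a\ >\ 19.3,
\]
which is a contradiction.

In the other two cases, let $\gamma$ be as in \S\ref{sec73}, and put $a'=o_F(\gamma)\ge0$.
Choose $y'\in\PP(\gamma)$ along which $F$ has order $a'$, and put $G=F_{y'}$.
This form has weight $k+a'$ and satisfies $o_G(0)\ge1$.

Suppose that $d=23$, so that $\gamma=21$.
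By Lemma \ref{descent} (2), we have $o_G(14)\ge1+a'$.
The pairs $(\beta,b)=(8,-8/23)$ and $(21,-19/46)$ have $t_{\beta,b}=48/73$ and $54/73$, respectively.
Hence $o_G(11)\ge a$ and $o_G(28)\ge a'$ by Lemma \ref{descent} (1).
Now Proposition \ref{Z73} gives
\[
k+a'\ \ge\ 17.74+0.585\,a+0.83\,(1+a')+0.4\,a'.
\]
Therefore $k\ge18.57+0.585\cdot0.85>19.06$, which is a contradiction.

Suppose that $d=24$, so that $\gamma=13$.
By Lemma \ref{descent} (2), we have $o_G(7)\ge1+a'$.
The pairs $(\beta,b)=(8,1/6)$ and $(13,-23/48)$ have $t_{\beta,b}=48/73$ and $50/73$, respectively.
Hence $o_G(11)\ge a$ and $o_G(14)\ge a'$.
Now Proposition \ref{Z73} gives
\[
k+a'\ \ge\ 17.74+0.585\,a+0.91\,(1+a')+0.83\,a'.
\]
Therefore $k\ge18.65+0.585\cdot0.66>19.03$, which is again a contradiction.

Theorem \ref{main1} is proved, and with it Theorem \ref{main2}.
\qed

\end{document}
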